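\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Log-Sobolev Decompositions of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the vertices of any weighted graph can be partitioned, cutting an
arbitrarily small constant fraction of the edge weight, so that the parts
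simultaneously satisfy Poincar\'e and log-Sobolev inequalities with constant
$\log n\,(\log\log n)^{O(1)}$. As in weak expander decompositions, a part may use
a share of the edges outside it. The classical Poincar\'e bound, obtained from
sparse cuts and Cheeger's inequality, is $O(\log^2 n)$, and ours is optimal up to
the $\log\log$ factors. It follows that the random walk watched on any part mixes
in nearly logarithmic time, and that bounded demands which are balanced on every
part have electrical flows of total length about $m\sqrt{\log n}$. A partition
with the Poincar\'e guarantee can be found in polynomial time.
\end{abstract}

\section{Introduction}
Schild, Rao, and Srivastava \cite{SRS} proved that the electrical flow between the
ends of a typical edge travels a distance of $O(\log^2 n)$. The sharp bound
$O(\log n)$ is now known \cite{GGNS}, and it leads to optimal oblivious routings
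\cite{GHRS}. One starting point of \cite{SRS} was that such statements are easy
when the random walk mixes in logarithmic time. They considered cutting a general
graph into expanding clusters, and set that plan aside in favor of Schur
complements. This paper is about how good such clusters can be.

Expander decomposition \cite{GR,KVV,ST} is the standard way of reducing a problem
on arbitrary graphs to the rapidly mixing case. Removing sparse cuts recursively
deletes an $\eps$ fraction of the edges and leaves parts of conductance
$\Omega(\eps/\log n)$. For cuts this cannot be improved \cite{MS,AALG}, and for
multicommodity flows nearly the same bound was recently obtained \cite{BJS,Anand}.
Electrical energies and random walks, however, are governed by the spectral gap.
The gap is reached through Cheeger's inequality, which squares the conductance and
gives $\Omega(\eps^2/\log^2 n)$. We study the following question:
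\begin{quote}
Is the second logarithm necessary, or does every graph split into parts that mix
almost as fast as a hypercube?
\end{quote}

To make this precise, let $G=(V,E,c)$ be a graph with $n\ge2$ vertices, positive
conductances $c_e$, weighted degrees $d_v>0$, and Laplacian $L$. For
$0<\eps\le1/2$, an {\em $\eps$-partition} is a partition $\Pc$ of $V$ in which the
edges between different parts have total weight at most $\eps\,c(E)$. For
$f:V\to\R$ and $S\subseteq V$, write $f_S$ for the degree-weighted mean of $f$ on
$S$, and let
$$\Var_S(f):=\sum_{v\in S}d_v(f_v-f_S)^2,\qquad
\Ent_S(f^2):=\sum_{v\in S}d_vf_v^2\log\frac{f_v^2}{(f^2)_S}.$$
We seek an $\eps$-partition with
\begin{equation}\label{eq:poincare}
\sum_{S\in\Pc}\Var_S(f)\le T\cdot f^TLf\qquad\text{for every }f
\end{equation}
and $T$ as small as possible. In words, $T\cdot G$ should spectrally dominate a
disjoint union of degree-weighted cliques on the parts. This is the spectral form
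of a {\em weak} expander decomposition, in which the parts are required to expand
simultaneously inside $G$ (see e.g.\ \cite{ST,LRW}). The classical argument gives
$T=O(\eps^{-2}\log^2n)$, and we know of no better published bound, even for
constant $\eps$.

\subsection{Three Examples}
The first example shows that one logarithm, and the factor $\eps^{-2}$, are needed.

\begin{example}[The Grid]\label{ex:grid}
Let $G$ be the grid $\{1,\dots,q\}^k$ with $q=\lfloor 1/(2\eps)\rfloor+1$; for
$\eps=1/2$ this is the hypercube. Any $\eps$-partition cuts at most an $\eps$
fraction of the edges in some direction $i$. A line in that direction has at most
$1/(2\eps)$ edges, so at least half of the $n/q$ lines lie inside parts. Take
$f(x)=x_i$. All degrees are at least $k$, so each such line contributes at least
$kq(q^2-1)/12$ to the left side of \eqref{eq:poincare}, while $f^TLf\le n$. Thus
$$T\ge \frac{k(q^2-1)}{24}=\Omega\left(\frac{\log n}{\eps^2\log(1/\eps)}\right).$$
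\end{example}

A relaxation time of $\log n$ by itself only gives a mixing time of $\log^2 n$.
To do better one replaces $\Var_S(f)$ by $\Ent_S(f^2)$, which gives a log-Sobolev
inequality. For this stronger inequality even expanders need a logarithm.

\begin{example}[Expanders]
Let $G$ be an unweighted $d$-regular expander, and let $\eps$ be smaller than its
conductance. The trivial partition satisfies \eqref{eq:poincare} with $T=O(1)$.
But every $\eps$-partition has a part $S$ with more than $n/2$ vertices, and the
indicator $f$ of one vertex of $S$ has $\Ent_S(f^2)\ge d\log(n/2)$ and $f^TLf=d$.
\end{example}

The last example indicates where recursive cutting is wasteful.

\begin{example}[The Diagonal Torus]\label{ex:torus}
Join distinct $x,y\in\Z_q^k$ when $y-x\in\{-1,0,1\}^k$, with $q$ a large
polynomial in $k/\eps$. Cutting one coordinate at a time produces boxes. Boxes of
side $s\gg k$ lose a $\Theta(k/s)$ fraction of the edges, so we need
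$s\approx k/\eps$, and their relaxation time is about $k^2/\eps^2$. However, the
function $\prod_i\sin(\pi x_i/s)$ on the same box has Rayleigh quotient
$O(k/s^2)$, so one of its level sets loses only an $O(\sqrt k/s)$ fraction. This is
the ``spherical cubes'' phenomenon of \cite{KORW,AK}. It pays to accumulate many
soft cuts and round only once.
\end{example}

\subsection{Our Results}
Throughout the introduction, $T$ denotes a quantity of order
$$T=O\left(\eps^{-2}\,\log(n/\eps)\,\big(\log\log(n/\eps)\big)^5\right).$$
The implied constant is absolute; in particular it does not depend on the weights.

\begin{theorem}\label{th:var}
Every weighted graph has an $\eps$-partition satisfying \eqref{eq:poincare}. One
can be found deterministically with $\mathrm{poly}(n/\eps)$ operations on real
numbers.
\end{theorem}

By Example \ref{ex:grid}, for constant $\eps$ this is optimal up to the
$\log\log n$ factors. The existence statement follows from a stronger result, in
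which variance is replaced by entropy and each part receives its own share of the
edges. For conductances $w$, write $\En_w(f):=\sum_{uv\in E}w_{uv}(f_u-f_v)^2$.

\begin{theorem}\label{th:ent}
Every weighted graph has an $\eps$-partition $\Pc$ and conductances $w^S\ge0$, for
$S\in\Pc$, such that $\sum_{S}w^S_e\le c_e$ for every edge $e$, and
$$\Ent_S(f^2)\le T\cdot\En_{w^S}(f)\qquad\text{for every }S\in\Pc\text{ and every }f:V\to\R.$$
\end{theorem}

Minimizing the right side over the values of $f$ outside $S$ gives an equivalent
statement: $G$ contains a sum of weighted subgraphs $G_S=(V,E,w^S)$ such that the
Schur complement of $G_S$ onto $S$ has log-Sobolev constant at least $1/T$. To
recover \eqref{eq:poincare}, apply the theorem to $1+sf$, use
$\Ent_S((1+sf)^2)=2s^2\Var_S(f)+O(s^3)$, and sum over $S$.

We stress what is not proved. The classical decomposition bounds the gap of the
{\em induced} graph $G[S]$, whereas $G_S$ may use edges outside $S$. The outside
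share can be made small, since the graphs $(1-\gamma)G[S]+\gamma G_S$ satisfy
Theorem \ref{th:ent} with $T/\gamma$, but our argument does not remove it. Also,
the algorithm certifies only \eqref{eq:poincare}, and it does not run in nearly
linear time.

\subsection{Applications to Electrical Flows and Random Walks}
Theorem \ref{th:var} says that, up to a factor of $T$, an electrical problem on
$G$ splits into a purely local problem and a problem on the contracted graph
$G/\Pc$, which has an $\eps$ fraction of the edge weight. Preconditioners of this
kind were built from high-conductance clusters in \cite{KM}.

\begin{corollary}\label{cor:flow}
Let $\Pc$ be as in Theorem \ref{th:var}. For a demand $b$ in the range of $L$, let
$\hat b$ be the vector of its sums over the parts, and put
$R(b):=\sum_vb_v^2/d_v+\hat b^TL_{G/\Pc}^+\hat b$. Then
$$R(b)/3\le b^TL^+b\le(5T+2)R(b).$$
In particular, if $G$ is unweighted with $m$ edges, $|b_v|\le d_v$, and
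$\hat b=0$, then the electrical flow routing $b$ has $\ell_1$ norm $O(m\sqrt T)$.
\end{corollary}
\begin{proof}
Recall that $b^TL^+b=\max_f\,(2b^Tf-f^TLf)$. The bound $f^TLf\le2\sum_vd_vf_v^2$
shows that the first term of $R(b)$ is at most $2b^TL^+b$. Restricting to functions
that are constant on parts shows that the second is at most $b^TL^+b$. Conversely,
write $f=g+h$, where $g=f_S$ on each part $S$. Then $\sum_vd_vh_v^2\le Tf^TLf$, and
hence $g^TLg\le(2+4T)f^TLf$. By Cauchy--Schwarz,
$(b^Tf)^2\le R(b)(5T+2)f^TLf$. Finally, the $\ell_1$ norm of the flow is at most
$\sqrt{m\,b^TL^+b}$, and $R(b)\le2m$ in the stated case.
\end{proof}

So for constant $\eps$, when such a demand ships $\Omega(m)$ units, its flow paths
have average length about $\sqrt{\log n}$, although the parts may have diameter of
order $\log n$. Theorem \ref{th:ent} answers the question about mixing.

\begin{corollary}
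Let $S$ be a part of the partition constructed for Theorem \ref{th:ent}. The
continuous-time random walk on $G$, with the clock running only while the walk is in
$S$, mixes from every starting vertex in time $O(T\log\log(n/\eps))$.
\end{corollary}
\begin{proof}
This chain is reversible with stationary law $\pi\propto d\one_S$. Its Dirichlet
form is given by the Schur complement of $G$ onto $S$, which dominates that of
$G_S$. A reversible chain with log-Sobolev constant at least $1/T$ has $\ell_2$
mixing time $O(T(1+\log\log(1/\min\pi)))$ \cite[Theorem 3.7]{DSC}. The construction
in Section \ref{sec:main} ensures that $\min\pi\ge\eps/(4n)$.
\end{proof}

Any finite reversible chain is a random walk on a weighted graph, and loops can be
dropped by a time change. When the states are configurations of $k$ spins, $\log n$
is of order $k$, so the improvement in relaxation time is from quadratic to nearly
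linear in the size of the system.

\subsection{Techniques}
Example \ref{ex:torus} suggests looking for a soft cluster $\psi\ge0$ that minimizes
its Rayleigh quotient plus $\tau$ times its entropy. This is the variational problem
behind log-Sobolev extremals \cite{Rothaus} and Perelman's entropy \cite{Perelman}.
The minimizer has Rayleigh quotient $O(\tau\log n)$, and the graph reweighted by
$\psi^2$ has log-Sobolev constant $\tau$, since a violating function could be
multiplied into $\psi$. Paying for refinements out of an entropy budget is also
familiar from measure decompositions such as \cite{Eldan}.

The difficulty is to turn $\psi$ into a set. A typical level set of $\psi$ contains
vertices at which $\psi$ is enormously larger than the threshold. The reweighted
walk may rely on these vertices, and $G$ does not have the capacity to imitate it
there. The top level sets do not have this defect, but they may be single vertices.

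The main new step is to penalize the maximum of $\psi$ as well. We show that a small
penalty costs only a constant factor in the functional inequality, and that it forces
$\psi$ to have a {\em plateau} at its maximum, carrying an $\Omega(1/\log n)$
fraction of its mass. We take a level set just below the plateau. A weighted Hardy
inequality then transfers the log-Sobolev inequality to this set, at a cost that is
polylogarithmic in its mass; this is the source of the $\log\log n$ factors. Finally
we remove the set and repeat, using multiplicative updates of the resistances, in
the spirit of \cite{CKMST}, so that no edge is overused.

\section{Entropies, Slices, and Reweighted Graphs}
This section sets up notation and proves the Hardy inequality. Logarithms are
natural and $0\log0=0$. A measure on a finite set $W$ is a nonnegative vector
$\rho$, and we write $\rho(F)=\sum_v\rho_vF_v$ and $\rho(A)=\rho(\one_A)$. For
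$F\ge0$ let
$$\Ent_\rho(F):=\rho\Big(F\log\frac{F\rho(W)}{\rho(F)}\Big)
=\inf_{s>0}\rho\Big(F\log\frac Fs-F+s\Big),\qquad
\Var_\rho(f):=\min_{s\in\R}\rho\big((f-s)^2\big).$$
The integrands in the two variational formulas are nonnegative, so both quantities
are monotone in $\rho$. For $\rho=d\one_S$ they are $\Ent_S$ and $\Var_S$.

\begin{fact}\label{fact:ent}
(a) If $F\ge0$ vanishes outside $A$ and $\rho(A)>0$, then
$\Ent_\rho(F)\ge\rho(F)\log(\rho(W)/\rho(A))$.
(b) For every $f$ and every constant $s$,
$\Ent_\rho((f+s)^2)\le\Ent_\rho(f^2)+2\rho(f^2)$.
\end{fact}
Part (a) is Jensen's inequality, and (b) is Rothaus's lemma
\cite[Lemma 5.1.4]{BGL}.

We use the truncation method of Maz'ya (see \cite{BCLS}). For $f\ge0$ and $k\in\Z$,
the $k$th {\em slice} of $f$ is
$$f^{[k]}:=\min\{1,(2^{-k}f-1)_+\}.$$
It vanishes where $f\le2^k$ and equals $1$ where $f\ge2^{k+1}$. The slices are
nondecreasing functions of $f$ and $f=\sum_k2^kf^{[k]}$, so for any conductances $w$,
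\begin{equation}\label{eq:slices}
\sum_k4^k\En_w(f^{[k]})\le\En_w(f).
\end{equation}
Similarly, for signed $f$ we have $\En_w(f_+)+\En_w(f_-)\le\En_w(f)$ and
$\En_w(|f|)\le\En_w(f)$.

Now fix conductances $a$ on $W$ with Laplacian $L_a$, a positive measure $\mu$, and
a function $\psi\ge0$. The {\em reweighted graph} has measure and conductances
$$\nu_v:=\mu_v\psi_v^2,\qquad \tilde a_{uv}:=a_{uv}\psi_u\psi_v.$$
Summing the identity
$(\psi_uf_u-\psi_vf_v)^2=\psi_u\psi_v(f_u-f_v)^2+(\psi_u-\psi_v)(\psi_uf_u^2-\psi_vf_v^2)$
over the edges gives the well-known ground state transform
\begin{equation}\label{eq:ground}
\En_a(\psi f)=\En_{\tilde a}(f)+\sum_vf_v^2\psi_v(L_a\psi)_v.
\end{equation}

On an edge $uv$, write $\nabla f=f_u-f_v$ and $\bar f=(f_u+f_v)/2$, so that
$\nabla(fg)=\bar f\,\nabla g+\bar g\,\nabla f$. For $t>0$, the {\em $t$-smoothing}
of a function $h$ is the function $g$ satisfying
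\begin{equation}\label{eq:smooth}
\nu(g\phi)+t\sum_e\tilde a_e\nabla g\,\nabla\phi=\nu(h\phi)\qquad\text{for all }\phi.
\end{equation}
This positive definite system determines $g$ on $\supp\,\psi$, and we set $g=h$
elsewhere. By the maximum principle $\min h\le g\le\max h$, and $\phi=1$ gives
$\nu(g)=\nu(h)$.

\begin{lemma}\label{lem:hardy}
Suppose that $e^{1-K}\le h\le1$, and let $g$ be the $t$-smoothing of $h$. Then for
every $f$,
$$\nu(hf^2)+t\,\En_{\tilde a}(f\sqrt g)\le K\nu(gf^2)+4K^2t\,\En_{\tilde a\bar g}(f).$$
\end{lemma}
\begin{proof}
Let $\Lambda=\log(e/g)$, which takes values in $[1,K]$, and put
$$I:=\sum_e\tilde a_e\,\overline{f^2}\,\nabla g\,\nabla\log g,\qquad
J:=\En_{\tilde a\bar g}(f).$$
Taking $\phi=f^2\Lambda$ in \eqref{eq:smooth} gives
$$\nu(hf^2\Lambda)+tI=\nu(gf^2\Lambda)+2t\sum_e\tilde a_e\,\bar\Lambda\,\bar f\,\nabla f\,\nabla g.$$
The logarithmic mean is at most the arithmetic mean, so
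$(\nabla g)^2\le\bar g\,\nabla g\,\nabla\log g$. Also $(\bar f)^2\le\overline{f^2}$.
The last term is therefore at most $2tK\sqrt{IJ}\le tI/2+2K^2tJ$, whence
$$\nu(hf^2)+tI/2\le K\nu(gf^2)+2K^2tJ.$$
On the other hand, $4(\nabla\sqrt g)^2\le\nabla g\,\nabla\log g$, so the product
rule gives $\En_{\tilde a}(f\sqrt g)\le I/2+2J$. Since $K\ge1$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{th:ent}}\label{sec:main}
The partition is built one part at a time. Each step uses the following proposition,
which supplies a nearly flat function $F$ of small energy, and the fraction
$\omega_e$ of each edge that its support needs in order to mix.

\begin{proposition}\label{prop:piece}
Let $a$ be conductances on a vertex set $W$, and let $\mu$ be a measure with
$\mu_v\ge1$ for all $v$ and $\mu(W)\le e^\ell$, where $\ell\ge1$. Let $\tau>0$ and
$K:=\lceil\log(150\ell)\rceil$. Then there are a function $F:W\to[0,1]$ with nonempty
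support $A$, and edge fractions $\omega=\omega'+\omega''\le1$ with
$\omega',\omega''\ge0$, such that:
\begin{enumerate}
\item[(i)] $\mu(A)\le3\mu(F=1)$ and $\En_a(F)\le3K\tau\ell\,\mu(A)$;
\item[(ii)] $\omega'_{uv}\le(y_u+y_v)/2$ for some $y\ge0$ with $\mu(y)\le\mu(A)$,
and $\sum_ea_e\omega''_e\le\tau\ell\,\mu(A)$;
\item[(iii)] $\Ent_{\mu\one_A}(f^2)\le O(K^4/\tau)\,\En_{a\omega}(f)$ for every $f$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:ent} given Proposition \ref{prop:piece}]
Scale the weights so that $c(E)=2n/\eps$. Make each vertex of degree less than $1$ a
part by itself, with $w^S=0$. This cuts weight at most $n=\eps c(E)/2$. Set
$$\delta:=\frac\eps{144},\qquad\ell:=\log\frac{8n}{\eps\delta},\qquad
\tau:=\frac{\delta^2}{K\ell}.$$

We maintain the set $W$ of unassigned vertices and the unused conductance
$a_e\in[0,c_e]$ of each edge, initially $c_e$. Depleted edges are made heavier by
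the weights
$$m_e:=\frac{2c_e^2}{a_e+\delta c_e}\in[c_e,2c_e/\delta],\qquad
\mu_v:=\sum_{e\in E:\,v\in e}m_e.$$
At all times $\mu_v\ge d_v\ge1$ on $W$ and $\mu(W)\le4c(E)/\delta=e^\ell$. While $W$
is nonempty:
\begin{itemize}
\item Apply Proposition \ref{prop:piece} to $\mu$ and the conductances $a$ inside $W$.
\item Let $S$ be a set $\{F>s\}$, $0<s<1$, that minimizes $c(S,W\setminus S)$.
\item Put $w^S:=a\omega/36$, and update $a\gets a-w^S$ and $W\gets W\setminus S$.
\end{itemize}
Clearly $\sum_Sw^S\le c$. Since $d\one_S\le\mu\one_A$, property (iii) gives the
required inequality with $T=O(K^4/\tau)=O(K^5\ell/\eps^2)$. It remains to bound the
weight that is cut.

Consider one round, with $a,m,\mu$ taken at its start. If $a_e\ge\delta c_e$, then
$c_e^2\le a_em_e$. Otherwise $c_e\le\delta m_e$. In either case
$$c_e|\nabla F|\le\frac{a_e(\nabla F)^2}{2\delta}+\delta m_e.$$
Sum this over the edges inside $W$ that meet $A$. By averaging over the threshold
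$s$, and then using (i),
\begin{equation}\label{eq:cut}
c(S,W\setminus S)\le\sum_ec_e|\nabla F|\le3\delta\mu(A)\le9\delta\mu(S).
\end{equation}

Next we bound the growth of $\mu$. The new conductance $a'_e$ is at least $a_e/2$, so
$m_e$ increases by
$$\frac{2c_e^2\,w^S_e}{(a_e'+\delta c_e)(a_e+\delta c_e)}
\le\frac{\omega_e}{18}\min\Big\{m_e,\frac{a_e}{\delta^2}\Big\}
\le\frac1{18}\Big(\omega'_em_e+\frac{\omega''_ea_e}{\delta^2}\Big).$$
By (ii), these increases add up to at most
$\frac1{18}(\frac12+1)\mu(A)\le\mu(S)/4$. Each edge has two ends, so the measure of
$W\setminus S$ grows by at most $\mu(S)/2$. Hence $\mu(W)$ drops by at least
$\mu(S)/2$ in the round. Initially $\mu(W)\le4c(E)$, so the values $\mu(S)$ over all
rounds sum to at most $8c(E)$. By \eqref{eq:cut}, the rounds cut weight at most
$72\delta c(E)=\eps c(E)/2$.
\end{proof}

The rest of this section proves Proposition \ref{prop:piece}.

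\subsection{A Soft Cluster with a Plateau}
Let $\eta:=\tau/12$. For nonzero $\psi:W\to[0,1]$, write $N=\mu(\psi^2)=\nu(W)$ and
define
$$\Phi(\psi):=\frac{\En_a(\psi)}N+\tau\log N+(\tau+\eta)\frac{\mu(\psi^2\log\psi^{-2})}N.$$
With $\eta=0$ this would be the Rayleigh quotient plus $\tau$ times the entropy, and
it would be invariant under scaling. Instead $\Phi(s\psi)=\Phi(\psi)-\eta\log s^2$,
so it is always best to scale up until $\max\psi=1$. On that compact set $N\ge1$, and
$\Phi$ is continuous and nonnegative. Thus a minimizer exists, and its value is at
most $\Phi(\one)\le\tau\ell$.

Given $\psi$, put
$$\lambda:=\Phi(\psi)+\eta-\tau\log N,\qquad
r_v:=\nu_v\big(\lambda+(\tau+\eta)\log\psi_v^2\big)-\psi_v(L_a\psi)_v.$$
Substituting \eqref{eq:ground} into the definition of $\Phi$ yields, for $f\ge0$ with
$\psi f\ne0$, the identity
\begin{equation}\label{eq:key}
\nu(f^2)\big(\Phi(\psi f)-\Phi(\psi)\big)
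=\En_{\tilde a}(f)-\tau\Ent_\nu(f^2)+\eta\,\nu\Big(f^2\log\frac e{f^2}\Big)-\sum_vr_vf_v^2.
\end{equation}
At $f=\one$ the first three terms on the right have vanishing gradient. Evaluating
and differentiating \eqref{eq:key} there gives
\begin{equation}\label{eq:r}
\sum_vr_v=\eta N,\qquad\frac{\partial\Phi}{\partial\log\psi_v}=-\frac{2r_v}N.
\end{equation}
Call $\psi$ {\em $\xi$-stationary} if $\max\psi=1$, $\Phi(\psi)\le\tau\ell$, and
$$\sum_{v:\,\psi_v<1}|r_v|+\sum_{v:\,\psi_v=1}(r_v)_-\le\xi.$$
By \eqref{eq:r}, a minimizer is $0$-stationary. Positive $\xi$ is needed only in
Section \ref{sec:alg}.

\begin{lemma}\label{lem:plateau}
If $\psi$ is $(\tau/24)$-stationary, then $\mu(\psi=1)\ge N/(26\ell)$. Moreover,
there is a function $F$ satisfying (i) whose support obeys
$\{\psi=1\}\subseteq A\subseteq\{\psi\ge1/2\}$.
\end{lemma}
\begin{proof}
We have $\lambda\le\tau\ell+\eta\le\frac{13}{12}\tau\ell$. Where $\psi_v=1$, we have
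$(L_a\psi)_v\ge0$ and so $r_v\le\lambda\mu_v$. By \eqref{eq:r},
$$\frac{\tau N}{12}=\sum_vr_v\le\frac{13}{12}\tau\ell\,\mu(\psi=1)+\frac\tau{24}.$$
Since $N\ge1$, the first claim follows.

For $0\le j\le K$ let $V_j:=\mu(\psi\ge1-j/(2K))$. Then
$V_K\le4N\le104\ell V_0\le e^KV_0$, so $V_{j+1}\le eV_j$ for some $j<K$. Define
$$F:=\min\{1,(2K(\psi-1)+j+1)_+\}.$$
Its support $A$ has the stated inclusions, and $\mu(A)\le V_{j+1}\le3\mu(F=1)$.
Because $F$ is a nondecreasing $2K$-Lipschitz function of $\psi$,
$$\En_a(F)\le2K\sum_ea_e\nabla F\,\nabla\psi=2K\sum_vF_v(L_a\psi)_v.$$
On $A$, the definition of $r$ gives
$(L_a\psi)_v\le\frac{13}{12}\tau\ell\mu_v+2(r_v)_-$. Hence
$\En_a(F)\le2K(\frac{13}{12}\tau\ell\mu(A)+\frac\tau{12})\le3K\tau\ell\mu(A)$.
\end{proof}

The next lemma shows that the plateau comes almost for free. The $\eta$ term in
\eqref{eq:key} is harmless when $f$ is a slice, and slices are all that we need.

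\begin{lemma}\label{lem:fk}
Let $\psi$ minimize $\Phi$. If $D\ge1$ and $\nu(\supp f)\le2^{-D}N$, then
$$\En_{\tilde a}(f)\ge\frac{\tau D}{36}\,\nu(f^2).$$
\end{lemma}
\begin{proof}
We may assume that $f\ge0$. Let $\phi$ be any function with values in $[0,1]$. Since
$r\ge0$, and $x\log(e/x)\le1$ on $[0,1]$, minimality and \eqref{eq:key} give
$$\tau\Ent_\nu(\phi^2)\le\En_{\tilde a}(\phi)+\eta\,\nu(\supp\,\phi).$$
(If $\psi\phi=0$ this is trivial.) Take $\phi=f^{[k]}$ and use Fact
\ref{fact:ent}(a):
\begin{equation}\label{eq:oneslice}
\tau D\log2\cdot\nu(f>2^{k+1})\le\En_{\tilde a}(f^{[k]})+\eta\,\nu(f>2^k).
\end{equation}
Let $\Sigma:=\sum_k4^k\nu(f>2^k)$, which is finite and at least $\nu(f^2)/3$.
Multiplying \eqref{eq:oneslice} by $4^k$, summing, and applying \eqref{eq:slices}, we
obtain
$$\En_{\tilde a}(f)\ge\Big(\frac{D\log2}4-\frac1{12}\Big)\tau\Sigma\ge\frac{\tau D}{12}\,\Sigma.
\qedhere$$
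\end{proof}

\subsection{From the Plateau to a Set}
We could finish by giving $A$ all of the conductances $\tilde a$. But the reweighted
graph may be about $\ell$ times heavier than $A$, and that would cost the logarithm
we are trying to save. So we thin it out, keeping each edge in proportion to how much
it is used by walks started in $A$.

\begin{proof}[Proof of Proposition \ref{prop:piece}]
Let $\psi$ minimize $\Phi$, and take $F$ and $A$ from Lemma \ref{lem:plateau}, so that
(i) holds. Put
$$\beta:=\frac{\nu(A)}N\ge\frac1{26\ell},\qquad h:=\frac{\one_A+\beta}2,\qquad
\rho:=h\nu,\qquad\pi:=\mu\one_A.$$
Then $e^{1-K}\le h\le1$ and $\nu(h)=\nu(A)$. Also $\rho\ge\beta\nu/2$ and
$\pi\le8\rho$.

Let $D$ range over the powers of two in $[1,2\ell]$, of which there are at most $2K$.
Let $g_D$ be the $t_D$-smoothing of $h$, where $t_D:=36K/(\tau D)$, and define
$$\omega_{uv}:=\frac{\psi_u\psi_v}{2K}\sum_D\frac{g_D(u)+g_D(v)}2\le1.$$
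Split $\omega=\omega'+\omega''$ according to the identity
$\bar g=\sqrt{g_ug_v}+\frac12(\nabla\sqrt g)^2$.

\medskip\noindent{\em Property (ii).}
Let $y:=\frac1{2K}\sum_D\psi^2g_D$. Then $\omega'_{uv}\le(y_u+y_v)/2$ by the AM--GM
inequality, and $\mu(y)\le\nu(A)\le\mu(A)$. Lemma \ref{lem:hardy} with $f=\one$ gives
$\En_{\tilde a}(\sqrt{g_D})\le K\nu(A)/t_D=\tau D\nu(A)/36$. As $\sum_DD\le4\ell$,
$$\sum_ea_e\omega''_e=\frac1{4K}\sum_D\En_{\tilde a}(\sqrt{g_D})\le\tau\ell\,\mu(A).$$

\medskip\noindent{\em Property (iii).}
Write $\En=\En_{a\omega}$ and $T_0:=288K^4/\tau$. Suppose that
$\nu(\supp f)\le2^{-D}N$ for one of our values of $D$. Lemma \ref{lem:fk}, applied to
$f\sqrt{g_D}$, gives $t_D\En_{\tilde a}(f\sqrt{g_D})\ge K\nu(g_Df^2)$. These two terms
can therefore be dropped from Lemma \ref{lem:hardy}. Since
$\tilde a\,\overline{g_D}\le2Ka\omega$, what remains is
\begin{equation}\label{eq:fkrho}
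D\,\rho(f^2)\le T_0\,\En(f).
\end{equation}

Now let $f$ be arbitrary, and subtract a $\nu$-median from it. Then \eqref{eq:fkrho}
with $D=1$ applies to $f_+$ and to $f_-$, so
\begin{equation}\label{eq:median}
\pi(f^2)\le8\rho(f^2)\le8T_0\,\En(f).
\end{equation}
By Fact \ref{fact:ent}(b), it suffices to bound $\Ent_\pi(f^2)$ for this shifted
function. There is nothing to prove if $\rho(f^2)=0$, so scale $f$ to make
$\rho(f^2)=\beta N/2$. Then
$$\nu(f^2)\le N,\qquad\pi(W)\le4\beta N=8\rho(f^2),\qquad
\max_Af^2\le\pi(f^2)\le4e^\ell.$$
For an integer $0\le k\le\ell$, choose a power of two $D$ with
$k+1\le D\le\max\{1,2k\}$. The slices $f_+^{[k]}$ and $f_-^{[k]}$ have supports of
$\nu$-measure at most $2^{-D}N$. For $k=0$ this is the choice of the median, and for
$k\ge1$ it is Markov's inequality. By \eqref{eq:fkrho},
$$(k+1)\,\pi(|f|>2^{k+1})\le8T_0\Big(\En(f_+^{[k]})+\En(f_-^{[k]})\Big).$$
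For $k>\ell$ the left side is zero. Finally, take $s=1$ in the variational formula for
the entropy, and group the vertices by the size of $|f|$:
\begin{align*}
\Ent_\pi(f^2)&\le\pi(W)+\pi(f^2\log f^2)\\
&\le8\rho(f^2)+2\pi(f^2)+\sum_{k\ge0}4^{k+2}\log(4^{k+2})\,\pi(|f|>2^{k+1})\\
&\le O(T_0)\,\En(f),
\end{align*}
where the last line uses \eqref{eq:median} and \eqref{eq:slices}.
\end{proof}

\section{Proof of Theorem \ref{th:var}}\label{sec:alg}
The functional $\Phi$ is not convex, but local search is enough for the variance
inequality. We count arithmetic operations, comparisons, square roots, logarithms and
exponentials of real numbers.

The procedure in Section \ref{sec:main} has at most $n$ rounds, and it is explicit
apart from the call to Proposition \ref{prop:piece}. So it suffices to implement that
proposition with (iii) replaced by
\begin{equation}\label{eq:test}
\Var_\pi(f)\le16T_0\,\En_{a\omega}(f)\qquad\text{for every }f.
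\end{equation}
Let $M:=e^\ell=O(n/\eps^2)$. In each call, $|W|$, $\mu(W)$ and $\sum_ea_e$ are at most
$M$, and $M^{-O(1)}\le\tau\le1$. Let $\xi:=M^{-C}$ for a large constant $C$. Start
from $\psi=\one$ and take steps of the following two kinds. After each step, rescale so
that $\max\psi=1$, which does not increase $\Phi$.

\medskip\noindent{\em Coordinate steps.}
If $\psi$ is not $\xi$-stationary, then some $v$ has $|r_v|>\xi/M$, and either $r_v<0$
or $\psi_v<1$. Move $\log\psi_v$ in the direction of the sign of $r_v$. By \eqref{eq:r},
$\Phi$ initially decreases at rate at least $2\xi/M^2$. Its second derivative in
$\log\psi_v$ is at most $M^{O(1)}$ as long as $\psi\le1$ and $N\ge1/2$, with an exponent
independent of $C$. So a step of length $\xi M^{-O(1)}$ lowers $\Phi$ by
$\xi^2M^{-O(1)}$, unless it is cut short because $\psi_v$ reaches $1$. A shortened step
does not increase $\Phi$ and enlarges the plateau, so at most $|W|$ of them occur in a
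row.

\medskip\noindent{\em Slice steps.}
If $\psi$ is $\xi$-stationary, construct $F$, $A$ and $\omega$ as in Section
\ref{sec:main}. Properties (i) and (ii) hold, since their proofs used only stationarity.
Test the quadratic inequality \eqref{eq:test} by Gaussian elimination, and stop if it
holds.

Otherwise we obtain a violating $f$. Clip $f$ to the interval $[\min_Af,\max_Af]$, scale
so that this interval has length $1$, and subtract a $\nu$-median. Then $f$ still
violates \eqref{eq:test}, and we have $|f|\le1$ and $\Var_\pi(f)\ge1/2$. Consider the
$O(\log M)$ slices $\phi$ of $f_+\sqrt{g_1}$ and $f_-\sqrt{g_1}$ with $\xi\le2^k<1$. We
claim that one of them has $\psi\phi\ne0$ and $\Phi(\psi\phi)<\Phi(\psi)-\xi$. The step
replaces $\psi$ by $\psi\phi$.

Suppose that the claim fails. Then \eqref{eq:key} and stationarity show that
\eqref{eq:oneslice} holds for these slices, with $D=1$, up to an additive error of
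$\xi M+\xi$. For $2^k<\xi$ it holds trivially with error $M$, and for $k\ge0$ both sides
vanish. Summing with weights $4^k$, the conclusion of Lemma \ref{lem:fk} with $D=1$
holds for each of $f_\pm\sqrt{g_1}$ up to an error of $2\xi M$. The proof of
\eqref{eq:median} now gives
$$\Var_\pi(f)\le\pi(f^2)\le8T_0\,\En_{a\omega}(f)+32t_1\xi M.$$
For large $C$ the last term is at most $1/4\le\Var_\pi(f)/2$. So $f$ satisfies
\eqref{eq:test}, a contradiction.

\medskip
Since $0\le\Phi\le\tau\ell$ throughout, the search stops after $M^{O(1)}$ steps, each
of polynomial cost. This proves Theorem \ref{th:var}. \qed

\end{document}
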